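\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\BS}{B{\mathit String}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Loop group representations and the elliptic cohomology of $\BS(G)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a simple, simply connected compact Lie group and let $\BS(G)$ be the fibre of the generator of $H^4(BG;\ZZ)$. We prove an Atiyah--Segal completion theorem for this space. At every prime, its height two Morava $E$-cohomology is a completion of the ring of Weyl invariant theta functions, which on the Tate curve is spanned by the characters of the positive energy representations of $LG$ of all levels. In particular, it is a power series ring in $\operatorname{rank}G+1$ variables. The comparison map already exists for $TMF(n)$ before completion. As an application we prove Brylinski's conjecture, unstably and for all $G$.
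\end{abstract}
\maketitle

\section{Introduction and Statement of Results}
In $K$-theory, the characteristic classes of principal $G$-bundles come from representations. The theorem of Atiyah and Segal \cite{AS69} identifies $K^0BG$ with a completion of the representation ring. If $G$ is simply connected of rank $\ell$, this is a power series ring on the $\ell$ fundamental representations. Brylinski \cite{Bry} proposed that in elliptic cohomology the part of the representations is played by the positive energy representations of the loop group, and that the bundles should carry a string structure.

The known computations concern the stable spin group. Building on \cite{KL,KLW}, Laures \cite{Lau} showed that at the prime $2$ the $K(2)$-local $TMF_1(3)$-cohomology of $\BS$ is a power series ring on the Pontryagin classes and one further class $r$. Laures and Olbermann \cite{LO} realized $r$ by comparing two Thom classes. A stable form of Brylinski's conjecture is also derived in \cite{Lau}. The unstable integral statement is left open there as Conjecture 5.1.

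In this paper we show that loop groups account for all string characteristic classes at height two, for every simple, simply connected compact Lie group $G$ and at every prime. Let $T$ be a maximal torus of $G$, of rank $\ell$, with Weyl group $W$ and cocharacter lattice $\Lambda$. We write $\BS(G)$ for the homotopy fibre of the generator
$$\xi: BG\lra K(\ZZ,4).$$
For $G=Spin(d)$ with $d\geq5$ this is the classifying space $\BS(d)$ of string bundles of rank $d$.

An elliptic spectrum \cite{AHS} is an even periodic ring spectrum $E$ together with an elliptic curve $C$ over $R=\pi_0E$ and an identification of their formal groups. We call it \emph{regular} if $R$ is a regular Noetherian domain of characteristic zero. The abelian scheme $A=C\otimes\Lambda$ carries Looijenga's line bundle $\cL$, and we consider the graded ring of invariant theta functions
$$J=\bigoplus_{m\geq0}H^0(A,\cL^m)^W .$$
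Evaluation at the origin is an augmentation $\varepsilon:J\to R$. For the Tate curve, $J_m$ has a basis given by the characters of the irreducible positive energy representations of $LG$ of level $m$. Thus $J$ is the form which the representation ring of $LG$ takes over an arbitrary elliptic curve.

\begin{thm}\label{map}
For every regular elliptic spectrum $E$ there is a natural homomorphism of $R$-algebras
$$\varphi: J\lra E^0\BS(G).$$
For the Tate curve it sends a theta series $\sum_k\theta_kq^k$, whose coefficients $\theta_k$ are virtual representations of $G$, to the series of associated bundles.
\end{thm}

Our main result says that $\varphi$ is a completion at the supersingular points.

\begin{thm}\label{main}
Let $p$ be any prime and let $E$ be the Morava $E$-theory of a supersingular elliptic curve over a perfect field of characteristic $p$. Then $E^*\BS(G)$ is concentrated in even degrees, and $\varphi$ induces an isomorphism
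$$J^\wedge_{\ker\varepsilon}\cong E^0\BS(G).$$
Moreover, there are theta functions $f_0,\ldots,f_\ell\in J$ such that
$$E^*\BS(G)\cong E^*[\![t_0,\ldots,t_\ell]\!],\qquad t_i=\varphi(f_i)-\varepsilon(f_i).$$
Their levels are the comarks $g_0,\ldots,g_\ell$ of the affine Dynkin diagram, that is, the levels of the fundamental representations of $LG$.
\end{thm}

Reduction modulo the maximal ideal of $R$ shows that the periodic Morava $K(2)$-cohomology of $\BS(G)$ is a power series ring in $\ell+1$ variables as well. The theorem makes no exception for the torsion primes of $G$. It gives $\lfloor d/2\rfloor+1$ generators for $\BS(d)$ at the prime $2$, and nine generators for $\BS(E_8)$ at the primes $2$, $3$ and $5$. It also explains why there is one generator more than in $K$-theory, as was found stably in \cite{Lau}: the affine Dynkin diagram has one more node than the finite one.

Theorem \ref{map} needs no completion, and this settles Brylinski's conjecture. For a positive energy representation $V=\bigoplus_{k\geq0}V_k$ which is irreducible, let $\chi_V=q^{a_V}\sum_k\ch(V_k)q^k$ be its normalized character. Here $a_V$ is the conformal weight minus $c/24$, with $c$ the central charge. By \cite{KP,KW} the characters of a given level are Jacobi forms for some congruence group $\Gamma(n)$.

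\begin{thm}\label{Bry}
Let $n\geq3$ and suppose that the normalized characters of level $m$ are invariant under $\Gamma(n)$. Then they form a basis of the module $J_m$ over $\pi_0TMF(n)$. The classes
$$\varphi(\chi_V)\in TMF(n)^0\BS(G)$$
have the elliptic character $q^{a_V}\sum_k[V_k]q^k$. In particular, Conjecture 5.1 of \cite{Lau} holds for all $d\geq 5$ and all $m$.
\end{thm}

Only the primes dividing $n$ are inverted here. For instance, the basic representation of $LE_8$ defines a class in $TMF(3)^0\BS(E_8)$.

The proofs have two main steps. In Section \ref{theta} we deduce from Davis's extension \cite{Dav} of Looijenga's theorem \cite{Loo} to arbitrary regular bases that a certain trace map is onto. This trace is the Gysin map of the flag bundle, so that Atiyah's argument \cite{Ati} for $K$-theory reduces everything to the maximal torus (Section \ref{flag}). In Section \ref{string} we identify the string cover of $BT$ with a formal neighbourhood in the total space of $\cL^{-1}$. The decisive point there is that the Weil pairing is perfect. Theorem \ref{Bry} is proved in Section \ref{loop}.

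Several of the ideas have a history. The link between theta functions, loop groups and equivariant elliptic cohomology is due to Grojnowski \cite{Gro} and Ando \cite{And}. Ganter \cite{Gan} interpreted the Weyl--Kac formula as a Gysin map over the complex numbers. That string extensions correspond to theta line bundles is part of Lurie's programme \cite{Lur}, and it was worked out complex analytically by Rezk \cite{Rez}. The relation between $K(\ZZ,3)$, cubical structures and Weil pairings is due to Ando and Strickland \cite{AnS}. Our map $\varphi$ extends the comparison of Thom classes used in \cite{Lau,LO}. We do not use equivariant elliptic cohomology. We also do not settle the conjectural splitting of $M{\mathit String}$, which is the motivation of \cite{Lau}.

\section{Theta functions}\label{theta}
This section contains the algebraic geometry that we need. Throughout, $R$ is a regular Noetherian domain of characteristic zero and $C$ is an elliptic curve over $R$.

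Let $P=\Hom(\Lambda,\ZZ)=H^2(BT;\ZZ)$ be the weight lattice. The class $\xi$ restricts to a $W$-invariant quadratic form $Q\in \operatorname{Sym}^2P=H^4(BT;\ZZ)$. We choose the sign of $\xi$ so that $Q$ takes the value $1$ on short coroots. Write $(\ ,\ )$ for the bilinear form with $(\nu,\nu)=2Q(\nu)$.

A weight $a$ defines a character $e^a$ of $T$ and a homomorphism $a:A\to C$. Let $I$ be the ideal sheaf of the zero section of $C$. For $V=\sum n_ae^a$ in the representation ring $\Rep(T)$ set
$$\cL(V)=\bigotimes_a(a^*I)^{\otimes n_a}.$$
If $V$ lies in the augmentation ideal $\mathfrak a$, then $\cL(V)$ is canonically trivial along the zero section of $A$. We call a trivialization or an isomorphism \emph{rigid} if it respects these data. Since all functions on $A$ are constant, rigid isomorphisms are unique when they exist.

The group $\mathfrak a^3$ is spanned by the products $(e^a-1)(e^b-1)(e^c-1)$. By the theorem of the cube, $\cL(V)$ therefore has a rigid trivialization for all $V\in\mathfrak a^3$. The first two Chern classes give isomorphisms $\mathfrak a/\mathfrak a^2\cong P$ and $\mathfrak a^2/\mathfrak a^3\cong\operatorname{Sym}^2P$. We fix
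$$U\in\mathfrak a^2\quad\text{with}\quad c_2(U)=Q,\qquad\text{and set}\quad \cL=\cL(U).$$
Up to rigid isomorphism $\cL$ does not depend on $U$. As $Q$ is invariant, $W$ acts on $\cL$ by rigid isomorphisms. The N\'eron--Severi class of $\cL$ is the positive definite form $(\ ,\ )$, so $\cL$ is ample. Set
$$S=\bigoplus_{m\geq0}H^0(A,\cL^m),\qquad J=S^W .$$
The $R$-algebra $S$ is finitely generated, and it is finite over $J$. Evaluation at the origin is a $W$-invariant augmentation $\varepsilon:S\to R$. Because $\cL$ is ample, $\varepsilon$ maps $S_m$ onto $R$ for all large $m$.

A $W$-linearized line bundle on $A$ is called \emph{good} if every reflection acts trivially on its restriction to the fixed scheme of that reflection. The following result is due to Looijenga \cite{Loo} over the complex numbers. Davis proves it over any connected regular base, by refining a construction of Friedman and Morgan. It is contained in his computation of the good line bundles and his section theorem.

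\begin{thm}[{\cite[Sections 3 and 4]{Dav}}]\label{Davis}
Up to line bundles from $\Spec R$, there is a unique good line bundle $\Theta$ on $A$ with class $(\ ,\ )$. The spectrum of $\bigoplus_{m\geq 0}H^0(A,\Theta^m)^W$ is an affine space bundle of relative dimension $\ell+1$ over $\Spec R$.
\end{thm}

\begin{cor}\label{poly}
Locally on $\Spec R$, the ring $J$ is a polynomial algebra on homogeneous generators of degrees $g_0,\ldots,g_\ell$.
\end{cor}
\begin{proof}
We first check that $\cL$ is good. Coroots are primitive in $\Lambda$, so the fixed scheme of the reflection $s_\alpha$ is the kernel of $\alpha:A\to C$. Over it, $s_\alpha$ acts on $\cL$ by a function which is $1$ at the origin. If $\alpha$ is primitive in $P$, the kernel is an abelian scheme and the function is constant. Otherwise $G=Sp(\ell)$. In that case $\cL$ is the exterior product of $\ell$ copies of $\cO(2\cdot0)$, up to a twist from the base. It is pulled back from $(C/\pm1)^\ell$, and so the sign changes act trivially over their fixed schemes.

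Theorem \ref{Davis} now shows that $J$ is smooth of relative dimension $\ell+1$ over $J_0=R$. Hence $J_+/J_+^2$ is locally free of rank $\ell+1$. Lifts of a homogeneous basis generate $J$, and they are algebraically independent for reasons of dimension. Their degrees can be computed in characteristic zero, where they are given in \cite{Loo}.
\end{proof}

Let $\tau=\sum_{\alpha>0}e^\alpha$, and let $D=\sum_{\alpha>0}\alpha^{-1}(0)$ be the divisor of the root kernels. Then $\cO(D)=\cL(-\tau)$.

\begin{prop}\label{trace}
There are a $W$-stable open neighbourhood $A'$ of the zero section and a function $u\in H^0(A',\cO(D))$ with
$$\sum_{w\in W}w(u)=1 .$$
\end{prop}
\begin{proof}
Choose $s\in S$ homogeneous of positive degree with $\varepsilon(s)=1$. Set $f=\prod_ww(s)$, and let $A'$ be the locus where $f$ does not vanish. The spectrum of $S'=S[f^{-1}]$ is a ${\mathbb G}_m$-torsor over $A'$, so $S'$ is regular. Its ring of invariants $J'=J[f^{-1}]$ is regular by Corollary \ref{poly}. A finite extension of regular domains is flat. Hence there is a $J'$-linear map $\mu:S'\to J'$ with $\mu(1)=1$. After passing to a homogeneous component we may assume that $\mu$ has degree zero.

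The extension of fraction fields is Galois with group $W$. Thus there is a unique element $u$ in the fraction field of $S'$ with
$$\mu(x)=\sum_{w}w(ux)\quad\text{for all }x\in S'.$$
By uniqueness $u$ is invariant under ${\mathbb G}_m$, that is, it is a rational function on $A$. Its trace is $\mu(1)=1$.

It remains to bound the poles of $u$. By construction $u$ lies in the inverse different of $S'$ over $J'$. It is therefore regular at all primes of height one with trivial inertia group. Suppose that $w\neq1$ lies in the inertia group of such a prime. The element $w$ acts nontrivially on every fibre of $A\to\Spec R$. So the prime is the preimage of a prime divisor $N\subset A$ which dominates $\Spec R$ and is fixed pointwise by $w$. It follows that $w-1$ has rank one on $\Lambda$. Hence $w=s_\alpha$ for a positive root $\alpha$, and $N$ is a component of $\ker\alpha$. The divisor $N$ determines $\alpha$, so the inertia group has order two. The residue field has characteristic zero, and thus the different has exponent one. Consequently the poles of $u$ on $A'$ are bounded by $D$.
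\end{proof}

\section{Descent along the flag bundle}\label{flag}
From now on $E$ is a regular elliptic spectrum with curve $C$. In this section we show that $E$-cohomology classes can be constructed on flag bundles and then descended.

The ring $E^0BT$ is the ring of functions on the formal completion $\hat A$ of $A$ along the zero section. It is a power series ring over $R$, and in particular a domain. We denote a virtual representation and its associated bundle by the same letter. The cohomology of the Thom spectrum of $V\in\Rep(T)$ is
\begin{equation}\label{thom}
\tilde E^0(BT^V)=\Gamma(\hat A,\cL(V)).
\end{equation}
This identification is compatible with products and with homomorphisms of tori, and the zero section of $e^a$, $a\neq0$, induces the inclusion $a^*I\subset\cO$ (compare \cite[Section 2]{AHS}).

For a space $X$ over $BG$ let $\pi:X_T\to X$ be the pullback of the $G/T$-bundle $BT\to BG$. Its tangent bundle along the fibres is $\tau$. The Pontryagin--Thom construction gives a map
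$$\pi_!:\tilde E^*(X_T^{-\tau})\lra E^*X$$
which is $E^*X$-linear and commutes with base change. By (\ref{thom}), the function $u$ of Proposition \ref{trace} defines a class in $\tilde E^0(BT^{-\tau})$. We also write $u$ for its pullbacks.

\begin{lemma}\label{one}
We have $\pi_!u=1$ in $E^0BG$.
\end{lemma}
\begin{proof}
The restriction of $\pi_!$ to $E^0BT\subset\Gamma(\hat A,\cO(D))$ is the Becker--Gottlieb transfer. By \cite{BM} it satisfies $\pi^*\pi_!g=\sum_ww(g)$. Let $\delta\in E^0BT$ be the product of the Euler classes of all roots. It is nonzero, and it is pulled back from a Chern class of the complexified adjoint bundle on $BG$. Since $\delta u$ has no poles, we obtain
$$\delta\cdot\pi^*\pi_!u=\pi^*\pi_!(\delta u)=\sum_ww(\delta u)=\delta .$$
Thus $\pi^*\pi_!u=1$. In particular $\pi_!u$ restricts to $1$ on a point, so it is a unit in $E^0BG$. The formula $\pi_!(u\,\pi^*x)=x\,\pi_!u$ now shows that $\pi^*$ is injective, and the claim follows.
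\end{proof}

\begin{prop}\label{descent}
For every space $X$ over $BG$ the map $\pi^*:E^*X\to E^*X_T$ is split injective. Its image consists of the classes $y$ with $p_1^*y=p_2^*y$ in $E^*(X_T\times_XX_T)$.
\end{prop}
\begin{proof}
By Lemma \ref{one} the map $y\mapsto\pi_!(uy)$ is a retraction. If $p_1^*y=p_2^*y$, then base change gives
$$\pi^*\pi_!(uy)=p_{1!}\,p_2^*(uy)=y\cdot p_{1!}\,p_2^*u=y\cdot\pi^*\pi_!u=y .$$
The converse inclusion is clear.
\end{proof}

Let $Z=BT\times_{BG}BT$. This is the Borel construction of the action of $T$ on $G/T$. The fixed points give maps $i_w:BT\to Z$ with $p_1i_w=id$ and $p_2i_w\simeq w$.

\begin{lemma}\label{fixed}
The integral cohomology of $Z$ is torsion free and even. For every complex virtual bundle $V$ on $Z$, the maps $i_w$ induce an injection
$$\tilde E^*(Z^V)\lra\prod_{w\in W}\tilde E^*(BT^{i_w^*V}).$$
\end{lemma}
\begin{proof}
By the Thom isomorphism we may assume $V=0$. Each Bruhat cell is a complex representation of $T$ without trivial summands. So $Z$ has a finite filtration whose subquotients are Thom spaces over $BT$, one for each $w$. This gives the first claim. With respect to the filtration, the restriction map is triangular. Its diagonal entries are the Euler classes of the cells, and these are nonzero elements of the domain $E^0BT$.
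\end{proof}

Applied to $X=BG$, the last two results give an unstable splitting principle.

\begin{cor}\label{BG}
Restriction is an isomorphism $E^*BG\cong(E^*BT)^W$.\qed
\end{cor}

\section{The cohomology of $\BS(G)$}\label{string}
In this section we construct the map $\varphi$ and prove Theorem \ref{main}. Set $X=\BS(G)$ and $Y=X_T$. Then $Y$ and $Y\times_XY$ are the homotopy fibres of $\xi$ over $BT$ and $Z$, respectively.

The spaces $BT$ and $Z$ have even, torsion free cohomology, and $\xi$ is nonzero on both. By the Serre spectral sequence, the groups $H^1(-;\ZZ)$ and $H^3(-;\ZZ)$ vanish for all four spaces $BT$, $Z$, $Y$ and $Y\times_XY$. On each of them, a complex virtual bundle $V$ of rank zero with $c_1=c_2=0$ therefore has a unique lift to $BU\langle6\rangle$. The $\sigma$-orientation $MU\langle6\rangle\to E$ of \cite{AHS} provides it with a Thom class $\sigma(V)$. These classes are natural, and they are multiplicative for sums of bundles. We will use the following property:
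\begin{equation}\label{cube}
\text{for $V\in\mathfrak a^3$, the class $\sigma(V)$ is the rigid trivialization of $\cL(V)$ on $\hat A$.}
\end{equation}
For $V=(e^a-1)(e^b-1)(e^c-1)$ this is the definition of the $\sigma$-orientation. The general case follows by multiplicativity.

The Chern class $c_2(U)=Q$ vanishes on $Y$, so $\sigma(mU)$ is defined there. By (\ref{thom}) a section $s\in S_m$ gives a class in $\tilde E^0(BT^{mU})$, which we pull back to $Y$. Define $\gamma(s)\in E^0Y$ by the equation
$$s=\gamma(s)\,\sigma(mU)\quad\text{in }\tilde E^0(Y^{mU}).$$
This is a homomorphism of $R$-algebras
$$\gamma:S\lra E^0Y,$$
whose restriction to the base point is $\varepsilon$. By (\ref{cube}) it does not depend on the choice of $U$. For the same reason it is equivariant for the action of $W$ on the bundle $Y\to X$.

\begin{prop}\label{phi}
There is a unique map $\varphi:J\to E^0X$ with $\pi^*\varphi=\gamma|_J$. It is a homomorphism of $R$-algebras, and it is natural for maps of regular elliptic spectra.
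\end{prop}
\begin{proof}
Let $f\in J_m$. The classes $c_2(p_1^*U)$ and $c_2(p_2^*U)$ on $Z$ agree, since both are pulled back from $\xi$. Hence $V=m(p_2^*U-p_1^*U)$ has a Thom class $\sigma(V)$ on $Z$. We claim that
$$p_2^*f=\sigma(V)\cdot p_1^*f\quad\text{in }\tilde E^0(Z^{m\,p_2^*U}).$$
By Lemma \ref{fixed} it suffices to check this after applying each $i_w^*$. By (\ref{cube}), the resulting equation says that $f$ corresponds to $w^*f$ under the rigid isomorphism $\cL^m\cong w^*\cL^m$. This holds because $f$ is invariant.

Now pull the equation back to $Y\times_XY$. There we have
$$\sigma(m\,p_2^*U)=\sigma(V)\,\sigma(m\,p_1^*U),$$
and so $p_1^*\gamma(f)=p_2^*\gamma(f)$. By Proposition \ref{descent}, $\gamma(f)$ comes from a unique class $\varphi(f)\in E^0X$. The remaining assertions follow from the injectivity of $\pi^*$ and the naturality of the $\sigma$-orientation.
\end{proof}

For the rest of this section, $E$ is the Morava $E$-theory of a supersingular curve $C_k$ over a perfect field $k$ of characteristic $p$. The ring $R$ is a power series ring in one variable over the Witt vectors of $k$, with maximal ideal $\mathfrak m$. By the Serre--Tate theorem it carries the universal deformation $C$ of $C_k$, and this makes $E$ a regular elliptic spectrum. The $E$-cohomology groups of a finite complex are finitely generated over the complete local ring $R$. So there are no $\lim^1$-terms, and the cohomology of a complex of finite type is the limit over its skeleta. In particular, a power series in classes which vanish on the base point converges.

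Let $K(\ZZ,3)\to BU\langle6\rangle$ be the fibre over $BSU$. The universal bundle is trivialized on it, so the $\sigma$-orientation defines a unit $\kappa\in E^0K(\ZZ,3)$. The next lemma is closely related to the results of \cite{AnS}. For $p=2$ compare also \cite[Section 3]{LO}.

\begin{lemma}\label{KZ3}
We have $E^*K(\ZZ,3)=E^*[\![\kappa-1]\!]$.
\end{lemma}
\begin{proof}
By Ravenel and Wilson, $E^*K(\ZZ,3)$ is even and ${\mathcal H}=\Spf E^0K(\ZZ,3)$ is a one-dimensional formal group over $R$ whose special fibre has height one (see \cite{RW}, and \cite{HL} for $E$-theory at all primes). Since the $\sigma$-orientation is multiplicative, $\kappa$ is a homomorphism ${\mathcal H}\to\hat{\mathbb G}_m$. We have to show that it is an isomorphism. Suppose that it is not. Then its reduction modulo $\mathfrak m$ factors through the Frobenius map. As ${\mathcal H}_k$ has height one, the reduction vanishes on ${\mathcal H}_k[p]$. This means that
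\begin{equation}\label{trivial}
\beta^*\kappa\equiv1\pmod{\mathfrak m}
\end{equation}
for every class $\beta\in H^3(B\Gamma;\ZZ)$, where $\Gamma=\ZZ/p\times\ZZ/p$. Indeed, such a class is annihilated by $p$.

Regard $\Gamma$ as the $p$-torsion subgroup of a two-dimensional torus with basic weights $a,b$. Then $E^0B\Gamma$ is the ring of functions on $C[p]\times C[p]$. Consider the virtual representation
$$V=(e^{pa}-1)(e^b-1)-(e^a-1)(e^{pb}-1).$$
It has $c_1=c_2=0$, so it has a Thom class $\sigma(V)$ over the classifying space of the torus. On the other hand, both of its terms restrict to zero on $\Gamma$. Over $B\Gamma$ we therefore have two lifts of $V$ to $BU\langle6\rangle$. As $H^1(B\Gamma;\ZZ)=0$, they differ by a class $\beta\in H^3(B\Gamma;\ZZ)$, and the ratio of their Thom classes is $\beta^*\kappa$.

We compute this ratio with (\ref{cube}). Up to inversion, $\cL((e^a-1)(e^b-1))$ is the Poincar\'e bundle ${\mathcal P}$ on $C\times C$. The class $\sigma(V)$ is the rigid isomorphism
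$$(p\times1)^*{\mathcal P}\cong{\mathcal P}^{\otimes p}\cong(1\times p)^*{\mathcal P}.$$
The other Thom class is given by the tautological trivializations of the two outer bundles on $C[p]\times C[p]$. The ratio of the two is the Weil pairing $e_p$ or its inverse. But the Weil pairing on $C_k[p]$ is perfect \cite[2.8]{KM}, so it is not the constant function $1$. This contradicts (\ref{trivial}).
\end{proof}

Let $\hat S$ and $\hat J$ be the completions of $S$ and $J$ at the kernels of $\varepsilon$. The maps $\gamma$ and $\varphi$ send these kernels to classes which vanish on the base point. Hence they extend to the completions.

\begin{prop}\label{torus}
The cohomology $E^*Y$ is even, and $\gamma$ induces an isomorphism $\hat S\cong E^0Y$.
\end{prop}
\begin{proof}
For some large $m$ choose $s\in S_m$ and $s'\in S_{m+1}$ with $\varepsilon(s)=\varepsilon(s')=1$. The quotient $t=s'/s$ trivializes $\cL$ near the zero section. Therefore
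$$\hat S=(E^0BT)[\![t-1]\!],$$
and the extension of $\gamma$ to $\hat S$ is linear over $E^0BT$.

The unit $\gamma(t)$ is the ratio of a Thom class which comes from $BT$ and the Thom class $\sigma(U)$. The lift $Y\to BU\langle6\rangle$ of $U$ covers a map $BT\to BSU$. Since $c_2(U)=Q$, it is an equivalence on the fibres $K(\ZZ,3)$. Thus $\gamma(t)$ restricts to $\kappa^{\pm1}$ on the fibre of $Y\to BT$.

For a pair $B'\subset B$ of finite subcomplexes of $BT$ consider the map
$$\prod_{i\geq0}E^*(B,B')\lra E^*(Y|_B,Y|_{B'}),\qquad(x_i)\mapsto\sum_ix_i\,(\gamma(t)-1)^i .$$
These maps are compatible with the long exact sequences. By Lemma \ref{KZ3} they are isomorphisms when $B$ is obtained from $B'$ by attaching one cell. By induction they are isomorphisms for all $B$. The claim follows by passing to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{descent} and \ref{torus}, the cohomology $E^*X$ is even and $\pi^*$ embeds $E^0X$ into $\hat S^W$.

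The group $W$ acts transitively on the fibres of the finite map $\Spec S\to\Spec J$, and it preserves the section defined by $\varepsilon$. So this section is, as a set, the full preimage of its image. It follows that $\hat S=S\otimes_J\hat J$. Since $\hat J$ is flat over $J$, we obtain $\hat S^W=\hat J$. The composite
$$\hat J\stackrel{\varphi}{\lra}E^0X\stackrel{\pi^*}{\lra}\hat S^W=\hat J$$
is the identity, and its second map is injective. Hence both maps are isomorphisms.

Finally, $R$ is local. By Corollary \ref{poly} we have $J=R[f_0,\ldots,f_\ell]$ with $f_i$ of degree $g_i$. The kernel of $\varepsilon$ is generated by the elements $f_i-\varepsilon(f_i)$, and $\hat J$ is the power series ring on them.
\end{proof}

\begin{remark}
By Corollary \ref{BG}, the ring $E^0BG$ is the completion of the weighted projective space $A/W=\operatorname{Proj}J$ at the image of the origin. The passage from $BG$ to $\BS(G)$ replaces this space by its affine cone. The cone is smooth, whatever the weights are, and this is why the answer in Theorem \ref{main} is uniform in $G$ and $p$. The theorem has no analogue at height one, where $K(\ZZ,3)$ is acyclic and $\BS(G)$ has the same cohomology as $BG$.
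\end{remark}

\section{Applications to representations of loop groups}\label{loop}
Fix $n\geq3$ and set $\cO_n=\ZZ[1/n,\zeta_n]$. The ring $R_n=\pi_0TMF(n)$ is the ring of functions on the modular curve $Y(n)$. This curve is smooth over $\cO_n$ with geometrically connected fibres \cite{KM}. The universal elliptic curve over it has a global Weierstrass equation, namely the Hesse form for $n=3$ and the Tate normal form for $n\geq4$. So $TMF(n)$ is a regular elliptic spectrum. The same holds for $K_{Tate}$, by which we mean $K$-theory with coefficients in $\cO_n(\!(q^{1/n})\!)$ together with the Tate curve. The elliptic character is the map of elliptic spectra
$$\lambda:TMF(n)\lra K_{Tate}$$
which belongs to the cusp at infinity. (In \cite{Lau} the variable $q^{1/n}$ is called $q$.)

We recall the description of theta functions on the Tate curve (see \cite{Loo,And}). The pullback of $I$ along the Tate uniformization is generated by
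$$\Phi(y)=(1-y)\prod_{k\geq1}\frac{(1-q^ky)(1-q^ky^{-1})}{(1-q^k)^2}.$$
If $U=\sum n_ae^a$, the pullback of $\cL$ is generated by $\Phi_U=\prod_{a\neq0}\Phi(e^a)^{n_a}$. We have $\Phi(qy)=-y^{-1}\Phi(y)$. Hence division by $\Phi_U^m$ identifies $S_m$ with the module of Laurent series $\theta=\sum_k\theta_kq^k$ in $q^{1/n}$, with coefficients in $\Rep(T)\otimes\cO_n$, which satisfy
\begin{equation}\label{quasi}
\theta(q^\nu z)=q^{-mQ(\nu)}z^{-m(\nu,\,\cdot\,)}\theta(z)\quad\text{for all }\nu\in\Lambda .
\end{equation}
The Weyl group acts on the coefficients. So $J_m$ consists of the solutions with $\theta_k\in\Rep(G)\otimes\cO_n$. The characters of positive energy representations of level $m$ are such solutions \cite[Chapter 14]{PS}.

\begin{proof}[Proof of Theorem \ref{map}]
The map was constructed in Proposition \ref{phi}, and it remains to identify it for $K_{Tate}$. By \cite[2.6, 2.7]{AHS}, the $\sigma$-orientation of $K_{Tate}$ is the restriction of the complex orientation with coordinate $\Phi$. Thus the Thom class $\sigma(mU)$ on $Y$ is the pullback of $\Phi_U^m$. This gives $\gamma(\theta)=\sum_k[\theta_k]q^k$. If $\theta$ is invariant, the right hand side is the pullback of the corresponding series of bundles over $\BS(G)$. Since $\pi^*$ is injective, that series is $\varphi(\theta)$.
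\end{proof}

Over the complex numbers, $\Phi$ is, up to an exponential factor, a Jacobi form of weight $-1$ and index $\frac12$. Since $U$ has rank zero and $c_1(U)=0$, the weights and the exponential factors cancel in $\Phi_U$. Hence the holomorphic sections of $\cL^m$ over $Y(n)(\CC)$ are the holomorphic solutions of (\ref{quasi}) which are invariant under $\Gamma(n)$ for the Jacobi action of weight $0$ and index $m$. We call such a solution a \emph{Jacobi form for $\Gamma(n)$} if all its translates under $SL_2(\ZZ)$ have Laurent expansions in $q^{1/n}$.

\begin{prop}\label{qexp}
Let $\theta=\sum_k\theta_kq^k$ be a Jacobi form for $\Gamma(n)$ of index $m$ with coefficients $\theta_k\in\Rep(G)\otimes\cO_n$. Then $\theta$ is the expansion of a unique element of the module $J_m$ over $R_n$. The class $\varphi(\theta)\in TMF(n)^0\BS(G)$ satisfies
$$\lambda\varphi(\theta)=\sum_k[\theta_k]q^k .$$
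\end{prop}
\begin{proof}
The $R_n$-module $S_m$ is finitely generated and projective, and its formation commutes with base change. Write it as a summand of a free module. The coordinates of $\theta$ are holomorphic functions on $Y(n)(\CC)$ which are meromorphic at the cusps. Their expansions at infinity lie in $\cO_n(\!(q^{1/n})\!)$. By the $q$-expansion principle \cite[1.6]{Kat} they belong to $R_n$. Thus $\theta$ comes from $S_m$. Uniqueness and invariance under $W$ follow from the injectivity of the $q$-expansion. The formula for $\lambda\varphi(\theta)$ follows from Theorem \ref{map} by naturality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bry}]
The span of the normalized characters of level $m$ is stable under $SL_2(\ZZ)$ by \cite{KP}. So under our hypothesis they are Jacobi forms for $\Gamma(n)$, and Proposition \ref{qexp} applies. It gives elements $\chi_V\in J_m$ and classes $\varphi(\chi_V)$ with the stated elliptic character. For $G=Spin(d)$, the additive extension of $V\mapsto\varphi(\chi_V)$ is the map asked for in \cite[Conjecture 5.1]{Lau}.

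It remains to show that the $\chi_V$ form a basis. The irreducible representations of level $m$ correspond to the solutions of $\sum_ig_ik_i=m$ in nonnegative integers. By Corollary \ref{poly}, their number is the rank of the projective module $J_m$. Since $R_n$ is regular, it suffices to show that the $\chi_V$ are linearly independent at every point of $Y(n)$ of codimension one.

At a point of characteristic zero this follows from the Weyl--Kac formula. The numerators of the characters are alternating sums over disjoint sets of classical theta functions, and these are linearly independent on each complex torus \cite[Chapter 13]{Kac}. Any other point of codimension one is the generic point of a fibre over $\cO_n$. There independence can be checked on the Tate curve. The lowest coefficients of the $\chi_V$ are the characters of distinct irreducible representations of $G$, and these are linearly independent modulo every prime.
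\end{proof}

\begin{remark}
Proposition \ref{qexp} applies to any combination of characters which is modular for $\Gamma(n)$, even if the individual characters are not. For odd $n$ it therefore produces unstable classes at the prime $2$ without any completion. In the other direction, choose $n$ such that the characters of all levels up to $\max_ig_i\leq6$ are invariant under $\Gamma(n)$. By Theorem \ref{Bry} and Corollary \ref{poly} they generate the algebra $J$. So at every prime not dividing $n$, the classes of these finitely many representations of $LG$ generate the ring of Theorem \ref{main} topologically.
\end{remark}

\end{document}
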